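\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\per}{\operatorname{per}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}

\title[The superstring vacuum amplitude]{Regularization and vanishing of the superstring vacuum amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the divergent integral over the moduli space of supercurves
that is meant to define the genus $g$ vacuum amplitude of the type II
superstring in flat ten-dimensional space. We prove that, for every
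$g\geq2$ and every cutoff given by plumbing coordinates, the
regularized integral converges as the cutoff is removed and that the
limit is zero. The contributions of all boundary strata are included.
The proof also shows that massless tadpoles and massless two-point
functions at zero momentum vanish in all genera.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A divergent integral acquires a value only after a cutoff has been
chosen, and the value usually depends on the choice. Felder and Kazhdan
\cite{FK} described this dependence for Hadamard's finite part: if the
function defining the cutoff is multiplied by $e^{2\varphi}$, the
finite part changes by a residue of the integrand, paired with
$\varphi$. Their motivation was superstring perturbation theory, whose
amplitudes are integrals over moduli spaces of supercurves that diverge
at the boundary. The most basic of these is the genus $g$ contribution
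to the vacuum amplitude, or cosmological constant, of the type II
superstring in flat ten-dimensional space. It has been expected since
the 1980s to vanish for every $g$, see \cite{Martinec}. In this paper
we show that it is well defined and that it does vanish.

The integrand is well understood. It is the supermeasure
\[
  \mu_g=\Psi\,\tilde\Psi\,h^5,
\]
where $\Psi$ is the super Mumford form \cite{Voronov}, $\tilde\Psi$ is
its conjugate, and $h$ is the inverse determinant of the difference of
two superperiod matrices. It lives on the space $\Gamma_g$ of pairs of
supercurves with the same underlying curve. Deligne proved that $\mu_g$
has no poles in the interior, see \cite{FKP1} and \cite{FKP3}, Section
2. Felder, Kazhdan and Polishchuk \cite{FKP2} determined the poles of
$\Psi$ at the boundary.

Much less is known about the integral. In genus two, D'Hoker and Phong
\cite{DP} showed that a push-forward of $\Psi$ vanishes after summation
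over spin structures, and Witten \cite{WittenMore} analysed the
boundary terms. The expansion of $\mu_2$ at the boundary is derived in
\cite{FKP3}, where a rigorous definition of the integral is left to
later work. In genus three, Dunin-Barkowski, Fedorov and Sleptsov
\cite{DFS} prove the vanishing of the summed push-forward and point out
that the contribution of the boundary remains to be treated. In
arbitrary genus there are physical arguments, notably those of Witten
\cite{Witten}, Section 8, and Sen \cite{Sen}. We know of no proof that
the integral exists for any $g\geq3$.

A vanishing statement in the interior of the moduli space does not
settle the question, because the integral is not absolutely convergent.
At a separating node there is a logarithmic divergence, so by \cite{FK}
one cannot expect a result for arbitrary cutoffs. In higher genus there
are further divergences: a cycle of five or more nodes behaves like
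$\int d^{10}k/|k|^{2j}$ near $k=0$, with $j\geq5$. Both kinds can
cancel only after integration over the moduli of the components. We
use the cutoffs of string field theory. One chooses local coordinates
at the punctures of all pointed surfaces, compatibly with plumbing, and
bounds the plumbing parameters $q,\tilde q$ from below. We call such a
choice a \emph{plumbing system}, see Definition \ref{d-system}.

\begin{theorem}\label{ti-1}
  Let $g\geq2$ and choose any plumbing system. Let
  $\Gamma_g(\epsilon)$ be the part of $\Gamma_g$ on which
  $q\tilde q\geq\epsilon^2$ at all necks. Then, for every $\eta>0$,
  \[
    \int_{\Gamma_g(\epsilon)}\mu_g=O\bigl(|\log\epsilon|^{-5+\eta}\bigr),
    \qquad\epsilon\to0.
  \]
  This holds separately for each choice of the parities of the two
  spin structures.
\end{theorem}

Thus the divergent terms and the finite part all vanish, for types IIA
and IIB alike, whatever the plumbing system. No projection of the
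moduli space onto its reduced space is used. The theorem is proved by
an induction on the genus that also involves surfaces with punctures,
and yields the following result.

\begin{theorem}\label{ti-2}
  In every genus $g\geq1$, the regularized one-point functions of
  massless Neveu--Schwarz states are $O(|\log\epsilon|^{-4+\eta})$.
  Their two-point functions at zero momentum are
  $O(|\log\epsilon|^{-3+\eta})$.
\end{theorem}

Both theorems are contained in Theorem \ref{t-main}, which bounds the
massless amplitudes with any number of punctures. The cutoffs are
defined in Section \ref{s-2} and the amplitudes in Section \ref{s-3}.
In Section \ref{s-4} we show that the integrands factorize along long
necks. This rests on an exact sewing formula for $\Psi$, proved in the
Appendix. Its leading term at a Neveu--Schwarz node is Theorem C of
\cite{FKP2}, where a Ramond version is conjectured.

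In Section \ref{s-5} we deduce a differential equation for the
dependence on the cutoff. It controls all corners of the moduli space
at once, provided that the one-point and two-point functions tend to
zero. In Section \ref{s-6} we prove this for one particular one-point
function, by integrating by parts on a moduli space with two Ramond
punctures. In Section \ref{s-7} we relate that function to the vacuum
amplitude and to the remaining ones, by integrating over the position
of a puncture.

Several of these steps make ideas from the physics literature precise.
The use of a supersymmetry identity in an induction on the genus is due
to \cite{Martinec,Witten,Sen}. The differential equation is a version
of Polchinski's flow equation \cite{Polchinski}, considered for strings
in \cite{BdA}, and we estimate it in the manner of \cite{KKS}. Section
\ref{s-7} is a form of the dilaton theorem \cite{DN,BZ}. The ghost
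insertions come from the operator formalism \cite{AG}. Our matter
factor extends Deligne's determinant. At zero momentum and with Ramond
punctures it is closely related to the constructions of Witten
\cite{WittenHol}, Appendix C, and Donagi \cite{Donagi}.

\section{Cutoffs on the moduli space}\label{s-2}
\subsection{Surfaces}
We use the definitions of \cite{FKP2}. A supercurve $X$ has a
distribution $\D$ of rank $0|1$, a Berezinian sheaf $\omega$ and a
derivation $\delta\colon\cO\to\D^{-1}=\omega(R)$, where $R$ is the sum
of the Ramond (R) punctures. A Neveu--Schwarz (NS) puncture also
determines a divisor of dimension $0|1$. A local equation $z$ of the
divisor of a puncture is called a \emph{coordinate}. It determines an
odd function $\theta$ up to sign. In the NS case the puncture is
$z=\theta=0$ and $\D$ is spanned by $D=\partial_\theta+\theta\partial_z$.
In the R case $\D$ is spanned by $D=\partial_\theta+\theta z\partial_z$.

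A \emph{surface} of type $(g,n)$, with $2g-2+n>0$, is a pair
$(X,\tilde X)$ of supercurves with the same underlying pointed Riemann
surface, where $\tilde X$ is holomorphic for the conjugate complex
structure. The two spin structures, and the types of the punctures on
the two sides, are independent. Each puncture $i$ thus has a left
\emph{end} $i$ on $X$ and a right end $\tilde\imath$ on $\tilde X$.

Surfaces are parametrized by a super-orbifold $\Gamma=\Gamma_{g,n}$,
whose reduced space is the quasidiagonal of \cite{FKP3}. Its functions
are smooth in the even coordinates and polynomial in the odd
coordinates of the left and right moduli spaces. Holomorphic changes of
coordinates act by Taylor expansion, so $\Gamma$ involves no choices.
We pass to the finite cover on which the sign of $\theta$ is chosen at
each R end. A \emph{sector} is the part of $\Gamma$ lying over one
connected component of the left moduli space and one of the right. If
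there are no R ends, it is given by two parities. We integrate over a
sector unless stated otherwise. Integrals over regions defined by
inequalities between even functions are defined by expanding the
Heaviside function in nilpotents.

\subsection{Plumbing systems}
Let $\cP$ be the space of surfaces with coordinates $z_i,\tilde z_i$ at
all ends, having conjugate reduced parts. A \emph{phase} is a change
$(z_i,\tilde z_i)\mapsto(\lambda z_i,\lambda^{-1}\tilde z_i)$ with
$|\lambda_{\mathrm{red}}|=1$. Two punctures $1,2$ of the same type, on
a possibly disconnected surface, are plumbed by
\begin{equation}\label{e-plumb}
\begin{aligned}
  &z_1z_2=q=t^2,&&\theta_2=it\theta_1/z_1&&\text{(NS)},\\
  &z_1z_2(1+\alpha\theta_1)=q,&&\theta_2=i(\theta_1-\alpha)&&\text{(R)},
\end{aligned}
\end{equation}
with $\alpha$ odd, and likewise on the right, with
$\tilde q_{\mathrm{red}}=\bar q_{\mathrm{red}}$. The resulting
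\emph{neck} has a left and a right \emph{side}, each of type NS or R.
Its \emph{length} is $y=-\log(q\tilde q)$. The original surface is
called the \emph{cut surface}.

\begin{definition}\label{d-system}
  A \emph{plumbing system} assigns to each surface coordinates at its
  ends, up to phases, smoothly on each $\Gamma_{g,n}$ and invariantly
  under isomorphisms and relabelling, in such a way that:
  \begin{enumerate}
  \item[(P1)] the reduced coordinates depend only on the underlying
    pointed curve and extend smoothly over $\overline{\cM}_{g,n}$;
  \item[(P2)] a surface of type $(g,n)$ obtained by plumbing with
    $y\geq T_0(g,n)$, using the coordinates of the system, carries the
    coordinates inherited from the cut surface.
  \end{enumerate}
\end{definition}

This is the usual notion of compatible local coordinates, see
\cite{Zwiebach,Sen,MZ}. We fix a plumbing system once and for all. We
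also need a variant, in which one puncture $x$ with two NS ends is
distinguished. An \emph{$x$-system} is a choice satisfying (P1) and
(P2) which agrees with the fixed system on components not containing
$x$. For a given genus our arguments involve only finitely many types
$(g,n)$.

\begin{lemma}\label{l-system}
  \
  \begin{enumerate}
  \item[(i)] For large $T$, the surfaces with no neck longer than $T$
    form a compact region $\Gamma^T$ with corners. Up to a finite group
    of symmetries, each face consists of the plumbings with $y=T$ of
    the region $\Gamma^T$ of a cut surface.
  \item[(ii)] Plumbing systems exist. Any two $x$-systems are joined by
    a smooth path of $x$-systems.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (i) By (P1), the reduced plumbing maps are tubular neighbourhoods of
  the boundary strata of $\overline{\cM}_{g,n}$. The spin structures on
  a plumbed curve are given by those on the cut curve and the signs in
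  \eqref{e-plumb}. For long necks the plumbing maps are local
  isomorphisms, as their Jacobian, computed in the proof of Proposition
  \ref{p-sew}, is invertible. By (P2), plumbing several necks does not
  depend on the order, and plumbing one neck does not change the
  lengths of the others.

  (ii) We use induction on $3g-3+n$. Outside a compact set the
  coordinates are prescribed by (P2), and the prescriptions agree on
  overlaps by the last remark. Coordinates modulo phases form an affine
  space, since we may take convex combinations of the $\log z$. So they
  extend over the compact set by a partition of unity, first on the
  reduced level and then with their nilpotent parts. Averaging makes
  them invariant. The same construction with a parameter gives paths.
\end{proof}

The region in Theorem \ref{ti-1} is $\Gamma^T_{g,0}$ with
$T=-2\log\epsilon$.

\section{Amplitudes}\label{s-3}
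\subsection{The Mumford form}\label{ss-mumford}
For a sheaf $\mathcal F$ on a family $\pi$ of supercurves put
$B(\mathcal F)=\operatorname{Ber}R\pi_*\mathcal F$. Let
$\Lambda=B(\omega)$, which is isomorphic to $B(\cO)$ by Serre duality.
For even line bundles there is a canonical isomorphism \cite{Voronov}
\begin{equation}\label{e-voronov}
  B(\cM\otimes\cN)\otimes B(\cO)\cong B(\cM)\otimes B(\cN).
\end{equation}
It is obtained from any meromorphic section of $\cM$, using that the
Berezinian of the restriction of an even line bundle to a divisor does
not depend on the line bundle. Applied to $\Pi\D$ and its inverse, it
gives
\[
  B(\D^2)\cong B(\omega(R))^2\otimes B(\cO)^3\cong\Lambda^5.
\]
The second isomorphism holds because $\theta$ is determined on $R$ up
to a sign and a shift. Now $\D^2$ is the sheaf of superconformal vector
fields. So $B(\D^2)$ is the canonical bundle $K$ of the moduli space,
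up to a factor $\omega|_i$ for each NS puncture. We obtain the
\emph{Mumford form}, a nowhere vanishing holomorphic section $\Psi$ of
$K\otimes\Lambda^{-5}\otimes\bigotimes_i\omega|_i^{-1}$. Adding an NS
puncture multiplies it by the tautological volume element of the curve.
We use the coordinates to trivialize the lines $\omega|_i$.

\subsection{Harmonic functions}
Let $P$ be the sum of the divisors of all punctures. Assume first that
there are so many NS ends that both spin structures, twisted by the NS
punctures, have no first cohomology. Then $\pi_*\omega(P)$ and its
right counterpart are vector bundles. Their sections have periods in
the first cohomology of the punctured surface, and the sum of the two
period maps is surjective. Its kernel $\K$ consists of the pairs
$(\delta f,\tilde\delta\tilde f)$ for which $F=f+\tilde f$ is single
valued. We call such an $F$ \emph{harmonic}. Near a puncture
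\[
  F=r_i\log(z_i\tilde z_i)+v_i+(\text{left terms})
  +(\text{right terms})+\cdots,
\]
where an NS end contributes $c_i\theta_i/z_i+a_i\theta_i$, an R end
contributes $w_i\theta_i$, and the dots are divisible by $z_i$ or
$\tilde z_i$.

The map $r=(r_i)$ identifies the even part of $\K$ with the hyperplane
$\sum r_i=0$. Its fibres are thus affine spaces over a purely odd
bundle $\K_0$. The coordinates and the symplectic volume on the
cohomology of the closed surface identify $\operatorname{Ber}\K_0$ with
$\Lambda\otimes\tilde\Lambda$. For $p_i\in\mathbb C$ with $\sum p_i=0$
and a monomial $\ell$ in the odd linear forms $c_i,a_i,w_i$ of all
ends, we define the Berezin integral
\begin{equation}\label{e-Z}
  Z(p;\ell)=\int_{r(F)=p}\exp\Bigl(\sum_i\bar p_iv_i(F)\Bigr)\,
  \ell(F)\,dF\ \in\ \Lambda\otimes\tilde\Lambda.
\end{equation}
If there are not enough NS ends, we add auxiliary NS punctures with
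$p=0$ and multiply $\ell$ by their forms $c$. This forces the new poles
to be absent, so the result does not depend on the auxiliary punctures.
In particular $Z$ is regular everywhere. On a disconnected surface it
is the product over the components.

Suppose now that there are no R ends and $p=0$. Put
\[
  h=Z\Bigl(0;\prod_ic_i\Bigr),
\]
the product being over all ends. It does not depend on the punctures.
If the spin structures have no sections, it is
$\det(\Omega-\tilde\Omega)^{-1}$ in the frames of normalized
differentials, so it agrees with the section $h$ of \cite{FKP3}. It
also defines $\mu_g$ in the remaining sectors. For ends $i\neq j$ let
$m_{ij}$ be the value of $Z$ obtained by replacing the factor $c_j$ by
$a_i$. By Cramer's rule there is a harmonic function $F_j$ with $r=0$
and
\begin{equation}\label{e-cramer}
  c_j(F_j)=h,\qquad c_i(F_j)=0,\quad a_i(F_j)=m_{ij}\quad(i\neq j).
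\end{equation}

\begin{lemma}\label{l-minors}
  Suppose that there are no R ends.
  \begin{enumerate}
  \item[(i)] If the two parities differ, then $h=0$.
  \item[(ii)] If they agree, then $m_{ij}=\pm m_{ji}$. Moreover, $h$
    times the value of $Z$ obtained by two such replacements is a
    $2\times2$ minor of $(m_{ij})$.
  \item[(iii)] In genus one, $h^2=0$ if both spin structures are odd.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Add auxiliary punctures if necessary, and let $N$ be the number of
  ends. By Serre duality $(c,a)$ embeds $\K_0$, of rank $0|N$, as a
  subbundle of $\cO^{0|2N}$. On $X$ we have the bilinear relation
  \begin{equation}\label{e-bilinear}
    \langle\per\delta f,\per\delta f'\rangle
    =2\pi i\sum\operatorname{Res}(f\,\delta f')
  \end{equation}
  for sections without residues, and similarly on $\tilde X$. The left
  and right periods of an element of $\K_0$ are opposite. Hence $\K_0$
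  is maximal isotropic for a split symmetric form
  $\sum\pm(c_ia_i'+a_ic_i')$. Up to a common unit, the values of $Z$
  are its Pl\"ucker coordinates. At a point, the dimension of
  $\K_0\cap\{c=0\}$ is the total number of sections of the two spin
  structures. Its parity determines the component of the isotropic
  Grassmannian. On the odd component the coordinate $h$ vanishes
  identically. In the even component the graphs of skew matrices are
  dense, which gives (ii). In case (iii), $h$ is an even nilpotent
  function on $\Gamma_{1,1}$, which has only two odd coordinates.
\end{proof}

\subsection{States}
Let $\sigma$ be the section of $\cP\to\Gamma$ given by the system,
after a local choice of phases. For an NS end $j$, let $G_j$ be the odd
vector field on $\cP$ that moves this end along $D$ and translates its
coordinate, leaving the curves and the other coordinates unchanged. We
call the $G_j$ \emph{rows}. If an $x$-system depends on a parameter
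$u$, then $\partial_u$ is also a row, attached to $x$. Along $\sigma$ a
row decomposes as $V=\sigma_*V'+V''$, where $V''$ changes only the
coordinates:
\[
  V''\log z_i=f_i(V)+b_i(V)\theta_i+O(z_i).
\]
The \emph{columns} are the linear forms $b_i$ for each end,
$\phi_i=f_i+f_{\tilde\imath}$ for each puncture, and $dy(V)=V'y$ for
each long neck. For lists $J$ of rows and $I$ of columns, let
$\langle J,I\rangle$ be the pairing of their exterior products, in the
super sense. It is zero if the lists have different lengths. For rows
$G_j$ and columns $b_i$ it is the permanent of the matrix $(b_i(G_j))$.

A \emph{state} consists of $J$, $I$ and five monomials
$\ell^1,\dots,\ell^5$. For momenta
$p_i=(p_i^1,\dots,p_i^5)\in\mathbb C^5=\mathbb R^{10}$ with sum zero,
its \emph{integrand} and its \emph{amplitude} are
\[
  \iota(p)=\Psi\,\tilde\Psi\,\langle J,I\rangle
  \prod_{\nu=1}^5Z(p^\nu;\ell^\nu),\qquad
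  \A^T(p)=\int_{\Gamma^T}\iota(p).
\]
Without punctures the integrand is $\mu_g$.

\begin{definition}
  A puncture is \emph{ordinary} if it has no column $\phi$, its R ends
  have no columns, and each of its NS ends $i$ is of one of the
  following kinds.
  \begin{enumerate}
  \item[(a)] It has the row $G_i$, no column, and contributes $c_i$ to
    all five monomials.
  \item[(b)] It has the column $b_i$, no row, and contributes $c_i$ to
    all five monomials.
  \item[(c)] It has no row or column. It contributes $c_i$ to four
    monomials, and $1$ or $c_ia_i$ to the fifth.
  \end{enumerate}
  Other punctures are \emph{marked}. So is $x$, when an $x$-system is
  used. An amplitude is ordinary if all its punctures are.
\end{definition}

Ordinary punctures carry the massless states: (c) gives the ten vector
states, and (a), (b) give the two ghost states. In each case the weight
under rescaling of $z_i$ cancels that of $\Psi$. So ordinary integrands
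do not depend on the phases, and at $p=0$ they are invariant under all
rescalings. The marked integrands that occur below are also independent
of the phases.

By Lemma \ref{l-minors}, the ordinary integrands at $p=0$ with one or
two punctures and no R ends vanish if the parities differ, since they
are divisible by $h^3$. Otherwise, with one puncture they are constant
multiples of $\Psi\tilde\Psi$ times
\begin{equation}\label{e-one}
  h^4m_{i\tilde\imath},\qquad h^5b_i(G_{\tilde\imath}),\qquad
  h^5b_{\tilde\imath}(G_i).
\end{equation}
With two punctures they are linear combinations of $\Psi\tilde\Psi$
times
\begin{equation}\label{e-two}
  h^3m_{ij}m_{kl},\qquad h^4m_{ij}b_k(G_l),\qquad
  h^5\langle\{G_i,G_j\},\{b_k,b_l\}\rangle,
\end{equation}
where $i,j,k,l$ are the four ends in some order.

\begin{lemma}\label{l-parity}
  Let $d$ be the odd dimension of $\Gamma$. If all rows are of the form
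  $G_j$ and all columns of the form $b_i$, then
  $\A^T(-p)=(-1)^d\A^T(p)$. If exactly one column is of the form
  $\phi_i$ instead, the sign is the opposite.
\end{lemma}
\begin{proof}
  Change the signs of $p$ and of all odd coordinates, and use
  homogeneous frames. The coefficients of $\Psi$ and $\tilde\Psi$, the
  functions $y$ and the entries $b_i(G_j)$ are even, while
  $\phi_i(G_j)$ is odd. In \eqref{e-Z}, the odd matrix entries are the
  values of $v_i$ on odd vectors and of $c_i,a_i,w_i$ on even vectors.
  These are exactly the entries that come with a single factor $p$ or
  $\bar p$. So $Z$ is unchanged, and the Berezin integral contributes
  $(-1)^d$.
\end{proof}

\section{Sewing}\label{s-4}
\subsection{The integrand on a long neck}
\begin{prop}\label{p-sew}
  Fix a state and a neck with $r\in\{0,1,2\}$ Ramond sides. Sum over
  the signs of $t,\tilde t$ on the NS sides and integrate over
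  $\alpha,\tilde\alpha$ on the R sides. Then the integrand becomes
  \begin{equation}\label{e-sew}
    \frac{dq\,d\tilde q}{q\tilde q}\int d^{10}k\;e^{-y|k|^2}
    \Bigl(\sum_sQ_s(k)\,\iota_s(p,k,-k)+O(|q|)\Bigr).
  \end{equation}
  The $\iota_s$ are finitely many integrands on the cut surface, with
  the given state at the old punctures and ordinary at the two new
  ones. The $Q_s$ are homogeneous polynomials of degree $r$ on
  $\mathbb R^{10}$, depending only on the state and the sector. For a
  separating neck there is no integral, and $k$ is determined by the
  momenta on either component.

  If the state contains the column $dy$ of this neck, the same holds
  with two changes. One of the new punctures gets an additional column,
  either $\phi$ or a column $b$ at an R end, and the $Q_s$ may have
  smaller degree.
\end{prop}
\begin{proof}
  We treat the three factors of the integrand in turn.

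  \emph{The factors $Z$.} A harmonic function on the plumbed surface is
  a harmonic function on the cut surface minus two discs whose Laurent
  coefficients are matched by \eqref{e-plumb}. For the lowest
  coefficients the equations are $r_1+r_2=0$ and
  \begin{equation}\label{e-low}
  \begin{aligned}
    &c_1=it\,a_2,\quad c_2=-it\,a_1&&\text{on an NS side},\\
    &w_1=iw_2+r_1\alpha&&\text{on an R side},\\
    &v_1-v_2=r_1y-iw_2\alpha+\cdots,
  \end{aligned}
  \end{equation}
  with the analogous equations on the right. The last line has one term
  containing $\alpha$ or $\tilde\alpha$ for each R side. The remaining
  equations express the higher polar coefficients through the regular
  ones by a trace class operator, which is holomorphic in the plumbing
  parameters and vanishes modulo $(q,\tilde q)$. We solve them by a
  Neumann series. This replaces $\K$ by a holomorphic deformation and
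  multiplies the measure by a Fredholm Berezinian, and neither changes
  modulo $(q,\tilde q)$. The implied identification of the lines
  $\Lambda$ is the sewing isomorphism of the Appendix, because $\delta$
  maps the nonconstant Laurent modes of $F$ to those of $\omega$.

  The odd equations in \eqref{e-low} are imposed by multiplying $\ell$
  by the corresponding linear forms. On an NS side the factor is
  \[
    (c_1-ita_2)(c_2+ita_1)\equiv c_1c_2+it\,(c_1a_1+c_2a_2)\mod q.
  \]
  Thus the coefficient of $t$ is of kind (c) at both ends. For a
  nonseparating neck the last equation is imposed by putting $r_1=k$
  and integrating $\exp\bar k(v_1-v_2-ky+iw_2\alpha+\cdots)$ over
  $k\in\mathbb C$. For a separating neck $r_1$ is determined, the
  equation fixes the relative constant of the two components, and the
  exponential in \eqref{e-Z} produces the same factor. In both cases
  each $\alpha$ or $\tilde\alpha$ is accompanied by exactly one factor
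  $k$ or $\bar k$.

  \emph{The Mumford form.} The tangent space at the plumbed surface is
  the quotient of the tangent space of $\cP$, extended by $q$ and
  $\alpha$, by the vector fields on the neck. Each such vector field is
  a regular mode at one end plus a multiple of a polar mode at the
  other. By Proposition \ref{p-mumford}, if we discard the polar modes,
  $\Psi$ is a constant times the Mumford form of the cut surface times
  $t^{-1}dq/q$ on an NS side, or $[dq/q\,|\,d\alpha]$ on an R side.

  \emph{The Jacobian and the pairing.} Modulo $(q,\tilde q)$, the only
  polar modes that occur are $G_1$ and $G_2$ on an NS side. They occur
  with coefficients proportional to $t$, together with the regular
  modes $\theta_2$ and $\theta_1$ of $\log z$, respectively. Let
  $E=(E_{ji})$ be the matrix of these coefficients, indexed by the new
  NS ends, and let $B_{ij}=b_i(G_j)$. The modes are odd, so the
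  Jacobian of the plumbing map is $\det(1-EB)^{-1}$, with a suitable
  sign convention for $E$. Decomposing a row $V$ on the plumbed surface
  replaces an entry $\beta(V)$ by the Schur complement
  \[
    \beta(V)+\sum_{j,i}\beta(G_j)\bigl(E(1-BE)^{-1}\bigr)_{ji}\,b_i(V).
  \]
  These are the formulas for a Gaussian integral. By Wick's theorem the
  product of the Jacobian and the new pairing is therefore, modulo
  $(q,\tilde q)$,
  \[
    \sum\pm\prod E_{ji}\cdot\bigl\langle J\cup\{G_j\},\,I\cup\{b_i\}\bigr\rangle.
  \]
  The sum is over the ways of choosing, on each NS side, either nothing
  or one of the pairs $(j,i)=(1,2),(2,1)$. So here the coefficient of
  $t$ is of kind (a) at one end and of kind (b) at the other. Modulo
  $(q,\tilde q)$ nothing in this step depends on $\alpha$.

  We now multiply the three factors. On an NS side we get $t^{-1}$
  times a holomorphic function of $t$. The sum over signs leaves the
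  coefficient of $t$, up to $O(q)$. It comes either from one of the
  five factors $Z$ or from the pairing, so the new ends are ordinary.
  On an R side the integral over $\alpha$ gives one factor $k$ or
  $\bar k$. This proves \eqref{e-sew}.

  Finally, by \eqref{e-plumb} the column $dy$ is $\pm(\phi_1+\phi_2)$
  plus multiples of $\alpha b_1$ and $\alpha b_2$ for each R side. The
  entries of these columns are given by the same Schur complement. This
  proves the last statement.
\end{proof}

From now on $c,C,N$ denote positive constants that do not depend on $T$
or on the momenta.

\begin{lemma}\label{l-remainder}
  For large $T$ and $y\geq T/2$, the remainder in \eqref{e-sew},
  integrated over $k$ and over the region $\Gamma^T$ of the cut
  surface, is $O(e^{-cy+C|p|^2})$. For fixed $T$, every amplitude is
  $O(e^{C|p|^2})$. Both bounds hold with two derivatives in $p$.
\end{lemma}
\begin{proof}
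  The second bound is clear from \eqref{e-Z}, as $\Gamma^T$ is compact.
  For the first, let $d$ be the largest possible number of necks and
  choose $T_0<T_1<\dots<T_{d+1}$. On every surface some interval
  $(T_j,T_{j+1}]$ contains no neck length. We decompose $\Gamma^T$
  according to the smallest such $j$ and the necks longer than
  $T_{j+1}$. Cutting these necks leaves a surface in a compact subset of
  $\Gamma^{T_j}$, which is defined by conditions on its own neck lengths.

  The proof of Proposition \ref{p-sew} applies to several necks at
  once. On each piece it writes the integrand as an integral over loop
  momenta of $\prod_ee^{-y_e|k_e|^2}$ times a function that is
  holomorphic in all plumbing parameters, with at most a simple pole in
  each $t$. The sums over signs remove these poles. The function is
  then $O(e^{C(|p|^2+|k|^2)})$, with $C$ depending only on $T_j$.

  We choose $T_{j+1}$ so large, in terms of $T_j$, that the Neumann
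  series converge and the Gaussians dominate this bound. The integrals
  over the lengths $y_e\leq T$ and the derivatives in $p$ then cost a
  power of $y$. The remainder has an additional factor $|q|=e^{-y/2}$.
\end{proof}

\subsection{Boundary terms}
\begin{lemma}\label{l-stokes}
  Let $p=0$ and consider a state that is ordinary at all punctures,
  except that it may contain the row $\partial_u$. Suppose that $J$ has
  one more element than $I$. Add to $I$ the column $dy$ of a face of
  $\Gamma^T$, integrate over that face, and sum over all faces. If
  $\partial_u\notin J$, the sum is zero. If $\partial_u\in J$, it is
  $\pm\partial_u\A^T$, where $\A^T$ is the amplitude of the state with
  $\partial_u$ removed.
\end{lemma}
\begin{proof}
  Describe each NS end $i$ by its position $(Z_i,\vartheta_i)$ in a
  holomorphic family of superconformal charts on the curve. The
  coordinate of the system has the form
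  \[
    z_i=\lambda_i\,(Z-Z_i-\vartheta\vartheta_i)
    \bigl(1+\beta_i(\vartheta-\vartheta_i)+O(Z-Z_i)\bigr).
  \]
  Up to powers of the $\lambda_i$, which cancel in the integrand, $G_j'$
  is $D_j=\partial_{\vartheta_j}+\vartheta_j\partial_{Z_j}$. For rows
  not attached to the end $i$, the column $b_i$ is likewise
  $\pm d\beta_i$.

  An end with a row contributes $c$ to all monomials. So the factor
  $\Psi\tilde\Psi\prod Z$ is a coordinate volume element times a
  function that depends neither on the positions of these ends nor on
  $u$. The vector fields $D_j$ and $\partial_u$ supercommute and
  preserve this volume element. The form $\bigwedge_Id\beta_i$ is
  closed, so
  \[
    \sum_{V\in J}\pm V\Bigl\langle J\smallsetminus V,\
    \bigwedge_Id\beta_i\Bigr\rangle=0.
  \]
  We multiply by the product of the Heaviside functions of the $T-y$
  and integrate by parts. The boundary terms are the pairings of $J$
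  with $dy\wedge\bigwedge d\beta_i$.

  In genus one we rigidify each curve by an end that has no row, if
  there is one. In our applications the other case occurs only without
  R ends. Odd spin structures then contribute zero by Lemma
  \ref{l-minors}, and for even ones we take the positions modulo
  translations, which commute with the $D_j$.
\end{proof}

\section{Dependence on the cutoff}\label{s-5}
\subsection{The flow equation}
The derivative of $\A^T$ with respect to $T$ is the sum of the integrals
over the faces of $\Gamma^T$. Lemma \ref{l-system}, Proposition
\ref{p-sew} and Lemma \ref{l-remainder} give
\begin{equation}\label{e-flow}
\begin{aligned}
  \partial_T\A^T(p)={}&\sum\int d^{10}k\;e^{-T|k|^2}Q(k)\,\A_0^T(p,k,-k)\\
  &+\sum e^{-T|k|^2}Q(k)\,\A_1^T(p',k)\,\A_2^T(p'',-k)
  +O(e^{-cT+C|p|^2}).
\end{aligned}
\end{equation}
The sums are finite, the new punctures are ordinary, and the degree of
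$Q$ is the number of R sides of the neck. We call the terms of the
first sum \emph{loop terms} and those of the second \emph{tree terms}.

We write $\A^T\prec T^d$ if, for every $\eta>0$, every multi-index $w$
with $|w|\leq2$ and all large $T$,
\[
  |\partial_p^w\A^T(p)|\leq
  C\,T^{d+|w|/2+\eta}(1+T|p|^2)^Ne^{C|p|^2}.
\]
These exponents add under products. We have
$e^{-T|k|^2}Q(k)\prec T^{-\deg Q/2}$, and integration over $k$ against
the Gaussian lowers the exponent by $5$.

\begin{theorem}\label{t-main}
  Let $\A^T$ be an ordinary amplitude of type $(g,n)$ with $\rho$
  Ramond ends.
  \begin{enumerate}
  \item[(i)] If $n\leq2$ and $\rho=0$, then $\A^T(0)=O(T^{n-5+\eta})$
    for every $\eta>0$.
  \item[(ii)] If $n\geq1$, then $\A^T\prec T^{n-3+\rho/4}$.
  \end{enumerate}
\end{theorem}

Theorems \ref{ti-1} and \ref{ti-2} are the cases $n=0$ and $n=1,2$ of
(i). The proof is by induction on $g$ and is completed in Section
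\ref{ss-end}. From now on we assume that Theorem \ref{t-main} holds in
genus less than $g$.

\subsection{Power counting}
\begin{prop}\label{p-power}
  \
  \begin{enumerate}
  \item[(i)] Consider an amplitude of genus less than $g$ with $m\geq1$
    marked punctures and $n$ ordinary ones, the latter having $\rho$
    Ramond ends. Then $\A^T\prec T^{\max(0,\,n+2m-3+\rho/4)}$.
  \item[(ii)] Let $n\leq2$. Suppose that the amplitudes of Theorem
    \ref{t-main} (i) of genus $g$ with $n$ punctures tend to zero and,
    if $n=2$, that those with one puncture do too. Then they satisfy
    the bound stated there.
  \item[(iii)] Part (i) of Theorem \ref{t-main} in genus $g$ implies
    part (ii) in genus $g$.
  \end{enumerate}
\end{prop}
\begin{proof}
  We prove (i) and (iii) together, by induction on the genus and then
  on the number of punctures. Put $d=n+2m-3+\rho/4$, with $m=0$ in case
  (iii). A neck with $r$ Ramond sides creates $2r$ Ramond ends. They add
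  $r/2$ to the exponent, and $Q$ subtracts $r/2$. Each amplitude on the
  right of \eqref{e-flow} has an ordinary puncture, so if it is marked
  its value of $d$ is nonnegative. By induction the loop terms are
  therefore $\prec T^{d-3}$ and the tree terms are $\prec T^{d-1}$.
  Integrating from a fixed $T_0$ and using Lemma \ref{l-remainder} gives
  (i). In case (iii) it gives the bound for $\partial_p^w\A^T$ whenever
  $d+|w|/2\geq0$.

  Three cases of (iii) remain. If $n=1$, then $p=0$ and the bound
  follows from Theorem \ref{t-main} (i). If $n=2$ and $\rho=2$, the odd
  dimension of $\Gamma$ is odd, so $\A^T(0)=0$ by Lemma \ref{l-parity}.
  If $n=2$ and $\rho=0$, the odd dimension is even, so the first
  derivatives vanish at $p=0$, and $\A^T(0)=O(T^{-3+\eta})$. In the last
  two cases Taylor's formula at $p=0$ gives the missing bounds.

  For (ii) put $p=0$ in \eqref{e-flow}. The loop terms are
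  $O(T^{n-6+\eta})$. A tree term is a product of two amplitudes without
  R ends at zero momentum. For $n=0$ and $n=1$ both have genus less than
  $g$, and the product is $O(T^{-7+\eta})$. For $n=2$ we have either two
  two-point functions of lower genus, or a one-point function times a
  three-point function of lower genus. By the case $n=1$ the product is
  $O(T^{-4+\eta})$. So $\partial_T\A^T(0)=O(T^{n-6+\eta})$, and we
  integrate from $T$ to infinity.
\end{proof}

\section{The supersymmetry identity}\label{s-6}
Let $M^T$ be the amplitude of type $(g,1)$ with integrand
$\Psi\tilde\Psi h^4m_{1\tilde1}$.

\begin{prop}\label{p-ward}
  If $g\geq1$, then $M^T\to0$ as $T\to\infty$, in each sector.
\end{prop}
\begin{proof}
  Consider surfaces of genus $g$ with two punctures $A,B$ whose left
  ends are R and whose right ends are NS. Take $p=0$, the single row
  $G_{\tilde A}$, no columns, and
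  \[
    \ell^\nu=w_A\,c_{\tilde A}\,c_{\tilde B}\quad(\nu\leq4),\qquad
    \ell^5=w_A\,w_B\,c_{\tilde A}.
  \]
  In physical terms this is the correlation function of a supersymmetry
  current and a massless fermion. If the sign of $\theta$ at an R end
  is changed, a factor $Z$ is unchanged when its monomial contains the
  corresponding $w$, and changes sign otherwise. This happens for an
  even number of factors, so the state does not depend on these signs.
  We fix the parity on the right and integrate over all left spin
  structures. By Lemma \ref{l-stokes} the sum of the face terms is zero.
  We evaluate them by Proposition \ref{p-sew}, up to exponentially small
  errors. There are four kinds of faces.

  (1) \emph{The neck is nonseparating.} The cut surface has genus $g-1$,
  one marked puncture, and three ordinary ones with at most four R
  ends. By Proposition \ref{p-power} (i) its amplitude is $\prec T^3$.
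  The face term is thus $O(T^{-2+\eta})$.

  (2) \emph{The neck separates $A$ from $B$.} Its left side is R and its
  right side is NS. A component of genus $g'$ has odd dimension
  $(2g'-1)+2g'$, which is odd. At least one of the two components has no
  column $\phi$. Its amplitude at zero momentum vanishes by Lemma
  \ref{l-parity}.

  (3) \emph{The neck cuts off a component of genus $g'<g$ with no other
  punctures.} This component has no R ends and has even odd dimension.
  If it receives the column $\phi$, its amplitude vanishes by Lemma
  \ref{l-parity}. Otherwise it is ordinary and $O(T^{-4+\eta})$. The
  other component has one marked puncture, $n=2$ and $\rho=2$, so its
  amplitude is $O(T^{3/2+\eta})$. The product tends to zero.

  (4) \emph{The neck cuts off a sphere containing $A$ and $B$.} Call the
  new puncture on the sphere $2$. In genus zero $\K_0$ is the direct sum
  of a left and a right part. These are the sections of $\cO(1)$ and of
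  $\cO(2)$ on the projective line, and the forms $w$ and $c$ are
  evaluations at the punctures. So the fifth factor $Z$ on the sphere
  vanishes unless the left end of $2$ contributes $1$ and the right end
  contributes $c_{\tilde2}a_{\tilde2}$. Hence a single term of
  \eqref{e-sew} survives, the one in which both $t$ and $\tilde t$ come
  from the fifth factor. On the component of genus $g$ its integrand is
  $\pm\Psi\tilde\Psi h^4m_{1\tilde1}$.

  The sphere has a single modulus $\zeta$, which is odd, so every even
  function on its moduli space is constant. The five factors $Z$ are
  nonzero constants, because in each of them the evaluations are
  linearly independent. It remains to compute $\phi_2(G_{\tilde A})$.
  Place $\tilde2$ at infinity, $\tilde B$ at $(0|0)$ and $\tilde A$ at
  $(1|\zeta)$. The leading coefficients of the coordinates of the system
  are constant. With an odd parameter $\varepsilon$, a constant multiple
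  of $G_{\tilde A}$ moves $\tilde A$ to
  $(1+\varepsilon\zeta\,|\,\zeta+\varepsilon)$. Returning its even
  coordinate to $1$ rescales the coordinate at infinity by
  $1+\varepsilon\zeta$. So $\phi_2(G_{\tilde A})$ is a nonzero multiple
  of $\zeta$, and the integral over the moduli of the sphere is nonzero.

  The left sphere is unique, so this boundary divisor of the left
  moduli space has one connected component for each parity in genus $g$.
  The faces of kind (4) thus contribute $\kappa_+M_+^T+\kappa_-M_-^T$,
  where the index is the left parity and $\kappa_\pm\neq0$. One of
  $M^T_\pm$ is zero by Lemma \ref{l-minors} (i). The other tends to
  zero by (1), (2) and (3).
\end{proof}

\section{Forgetting a puncture}\label{s-7}
We now consider amplitudes at $p=0$, without R ends, with ordinary
states at $x$ and at $n\leq1$ further punctures. If $n=1$ we call the
further puncture $x'$, and if $n=0$ we assume $g\geq2$. By Lemma
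\ref{l-minors} we may assume that the parities agree. We want to
integrate over the position of $x$. The cutoff does not respect the
forgetful map, so we first change it.

\subsection{The forgetful system}
Choose a small radius such that the coordinate discs of the fixed
system of that radius are disjoint from each other and from the necks.
Choose a function $\psi$ of $z\tilde z$, with values in $[0,1]$, that
is supported in the disc and equal to $1$ near its centre. We define an
$x$-system as follows.

Suppose that the surface remains stable when $x$ is forgotten. At each
other puncture start with the coordinates $z,\tilde z$ of the surface
without $x$, and put
\[
  y'=-\psi(x)\log\bigl(z(x)\tilde z(x)\bigr)\geq0.
\]
At an R end replace $z$ by $z\,(1+\psi(x)\theta(x)\theta)$. Then
multiply the coordinates at both ends by $e^{y'/2}$. When $x$ is close
to the puncture, the new coordinates satisfy $z\tilde z(x)=1$, and
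$\theta(x)=0$ at an R end.

On a sphere with punctures $1,2,x$ take $z_1z_2=1$ with the same
normalization. At $x$ take the translate of the coordinate $\log z_1$
of the cylinder. On the other surfaces choose the coordinates at $x$ as
in Lemma \ref{l-system}.

Plumbing commutes with forgetting $x$, so (P2) holds. When $x$ is close
to a puncture, the neck separating these two from the rest has length
$y'$. When $x$ is in the disc at one end of a neck of length $y$,
forgetting $x$ changes the length to $y+y'$, up to terms containing
$\alpha$ or $\tilde\alpha$.

Let $W^T$ be the region where the surface without $x$ lies in
$\Gamma^T_{g,n}$ and, if $n=1$, where $y'\leq T$ at $x'$.

\begin{prop}\label{p-compare}
  If $n=1$, assume that the ordinary one-point functions of genus $g$
  are $O(T^{-4+\eta})$. Then the amplitude for the fixed system differs
  by $o(1)$ from the integral over $W^T$ of the integrand for the
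  forgetful system.
\end{prop}
\begin{proof}
  \emph{Step 1: changing the system.} Join the fixed system to the
  forgetful one by a path of $x$-systems. By Lemma \ref{l-stokes} the
  derivative of the amplitude along the path is a sum of face terms.

  For a nonseparating neck, the cut surface has at most two marked and
  two ordinary punctures, with $\rho\leq2$. Its amplitude is
  $\prec T^{7/2}$, so the face term is $O(T^{-3/2+\eta})$.

  For a separating neck, the component not containing $x$ has one or
  two punctures and no R ends. If it receives the column $\phi$, its
  amplitude is zero by Lemma \ref{l-parity}. Otherwise it is ordinary.
  With one puncture it is $O(T^{-4+\eta})$, and the other component is
  $O(T^{2+\eta})$. With two punctures it has genus less than $g$ and is
  $O(T^{-3+\eta})$, and the other component is $O(T^{1+\eta})$.

  All these bounds are uniform along the path. So the amplitudes for
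  the two systems differ by $o(1)$.

  \emph{Step 2: changing the region.} For the forgetful system
  $W^T\subset\Gamma^T$. The difference consists of the surfaces on which
  $x$ lies in a neck that becomes longer than $T$ when $x$ is forgotten.
  The point $x$ divides this neck into two parts, and we cut the longer
  one. The cut surface has new punctures $1,2$, with $x$ in the disc at
  $1$ and $0\leq y'\leq T$. The length of the part that was cut ranges
  over
  \[
    \max(y',T-y')\leq y\leq T.
  \]
  In particular $y\geq T/2$, so Proposition \ref{p-sew} and Lemma
  \ref{l-remainder} apply. On an R side the lower limit is shifted by a
  multiple of $\alpha$. Expanding in this nilpotent shift replaces
  integration over $y$ by evaluation at the endpoint, which does not
  increase the bounds below.

  Fix the even position $z$ of $x$ in the disc and integrate over its
  odd position. We get an amplitude on the cut surface with $x$
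  forgotten, which we regard as marked at $1$. It satisfies
  \eqref{e-flow}, since \eqref{e-sew} is an identity of densities and
  plumbing at other punctures preserves $z$. Its initial value and its
  remainders are bounded uniformly in $z$, relative to the measure
  $d^2z/|z|^2$, by Proposition \ref{p-sew} for the neck of length $y'$.
  So the proof of Proposition \ref{p-power} (i) applies to it, with
  $m=1$ and uniformly in $z$.

  The integrations over $y$ and $z$ cost a factor $T^2$. For a
  nonseparating neck there are at most two ordinary punctures, with
  $\rho\leq2$, and we obtain $O(T^{2+3/2-5+\eta})$. For a separating
  neck both components have genus less than $g$. The one containing $x$
  has at most one ordinary puncture and is $O(T^\eta)$. The other is
  ordinary with one or two punctures and is $O(T^{-3+\eta})$. In both
  cases the result tends to zero.
\end{proof}

\subsection{Integration over the position of $x$}
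The fibres of the forgetful map have dimension $2|2$. On them, sections
of $\omega\otimes\tilde\omega$ are densities.

\begin{lemma}\label{l-twoform}
  If $\Theta$ is a closed two-form on the compactified fibre, then
  $\int\Theta(D,\tilde D)$ is, up to a universal sign, the integral of
  the de Rham class of $\Theta$ over the underlying surface.
\end{lemma}
\begin{proof}
  Since $D$ and $\tilde D$ anticommute, $\Theta(D,\tilde D)$ is a total
  derivative if $\Theta$ is exact. So we may assume that
  $\Theta=f(z,\tilde z)\,dz\,d\tilde z$ is supported in a chart. Then
  $\Theta(D,\tilde D)=\pm\theta\tilde\theta f$.
\end{proof}

\begin{lemma}\label{l-fibre}
  For the forgetful system the following integrals over the position of
  $x$ converge as the radius of a disc removed around $x'$ tends to
  zero.
  \begin{enumerate}
  \item[(i)] $h\int m_{x\tilde x}=\kappa gh^2$, with a universal
    constant $\kappa\neq0$.
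  \item[(ii)] $\int m_{x\tilde x'}m_{\tilde xx'}$ and
    $\int m_{xx'}m_{\tilde x\tilde x'}$ are constant multiples of
    $h\,m_{x'\tilde x'}$.
  \item[(iii)] $\int b_{\tilde x}(G_x)$ and $\int b_x(G_{\tilde x})$ are
    constants.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (i) Let $\gamma$ be a class in the first cohomology of the closed
  surface. By Cramer's rule there are holomorphic sections $s_\gamma$ on
  $X$ and $\tilde s_\gamma$ on $\tilde X$ whose periods $P\gamma$ and
  $\tilde P\gamma$ add up to $h\gamma$. By \eqref{e-bilinear} the images
  of $P$ and $\tilde P$ are isotropic. Hence
  \[
    h\langle P\gamma,\gamma'\rangle=\langle P\gamma,\tilde P\gamma'\rangle
    =h\langle\gamma,\tilde P\gamma'\rangle.
  \]
  It follows that $h\tr P=h\tr\tilde P=gh^2$.

  For a right end $\tilde\jmath$ let $(u,\tilde u)$ be the differentials
  of the function $F_{\tilde\jmath}$ of \eqref{e-cramer}. Then $u$ is
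  holomorphic, $u(x)=m_{x\tilde\jmath}$, and by \eqref{e-bilinear}
  \[
    h\langle\per u,\gamma\rangle=\langle\per u,\tilde P\gamma\rangle
    =-\langle\per\tilde u,\tilde P\gamma\rangle
    =\pm2\pi i\,h\,\tilde s_\gamma(\tilde\jmath).
  \]
  Thus $h\,m_{x\tilde\jmath}$, a holomorphic section on
  $X\times\tilde X$, has matrix of double periods $\pm2\pi i\,h\tilde P$.
  It is the value on $(D,\tilde D)$ of a closed two-form with these
  periods. We restrict this form to the diagonal and apply Lemma
  \ref{l-twoform}. The result is $\pm2\pi i\,h\tr\tilde P$.

  (ii) Let $(s,\tilde s)$ and $(u,\tilde u)$ be the differentials of
  $F_{x'}$ and $F_{\tilde x'}$. The two integrands are $u\tilde s$ and
  $s\tilde u$. The first is regular. By Lemma \ref{l-twoform} its
  integral is, up to sign,
  \[
    \langle\per u,\per\tilde s\rangle=-\langle\per u,\per s\rangle
    =\pm2\pi i\,h\,m_{x'\tilde x'}.
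  \]
  For the second, write $s=\delta f$ and
  $\tilde u=\tilde\delta\tilde f$ near $x'$, with $f=f_0+\theta f_1$ and
  $\tilde f=\tilde f_0+\tilde\theta\tilde f_1$. Only $f_1$ and
  $\tilde f_1$ have poles, and the integral over $\theta,\tilde\theta$
  is $\pm f_0'\tilde f_0'$, which is regular. We cut off the pole of
  $f_1$ smoothly, and then that of $\tilde f_1$ in a smaller disc. In
  each transition region one of the two functions is still holomorphic.
  So the integral over $\theta,\tilde\theta$ is unchanged, and so are
  the periods. Lemma \ref{l-twoform} gives
  $\pm\langle\per s,\per\tilde u\rangle=\mp\langle\per s,\per u\rangle$,
  and we conclude as before.

  (iii) In the notation of Lemma \ref{l-stokes} the first integrand is
  $\pm D\beta_{\tilde x}$. Under changes of charts $\beta_{\tilde x}$
  transforms as a connection on $\tilde\omega$ in the direction
  $\tilde D$. Near $x'$ it is the flat connection of the cylinder, so
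  the integrand vanishes there. Two such connections differ by a section
  of $\tilde\omega$ with compact support, which contributes a total
  derivative. We may thus use the connection of a metric that is
  cylindrical near $x'$. Then the integrand is $\Theta(D,\tilde D)$ for
  the curvature form $\Theta$, and by Lemma \ref{l-twoform} the integral
  is a universal multiple of $2g-2+n$. The second integral is treated in
  the same way.
\end{proof}

\begin{prop}\label{p-soft}
  Let $I^T$ be the integral of $\mu_g$ over $\Gamma^T_{g,0}$.
  \begin{enumerate}
  \item[(i)] If $g\geq2$, then $M^T=\kappa gI^T+o(1)$, and every
    ordinary one-point function is a constant multiple of $I^T$, up to
    $o(1)$.
  \item[(ii)] If $g\geq1$ and the ordinary one-point functions of genus
    $g$ are $O(T^{-4+\eta})$, then the ordinary two-point functions
    without R ends tend to zero at $p=0$.
  \end{enumerate}
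\end{prop}
\begin{proof}
  By Proposition \ref{p-compare} we may integrate over $W^T$ and use the
  forgetful system. For $n=0$ this region is the full preimage of
  $\Gamma^T_{g,0}$. So (i) follows from \eqref{e-one} and Lemma
  \ref{l-fibre} (i), (iii).

  For (ii), the total numbers of rows and columns are equal. We take as
  $x$ a puncture with at least as many rows as columns. Moving $x$ only
  rescales the coordinates at $x'$. Hence $b_i(G_j)=0$ if $j$ is an end
  of $x$ and $i$ is an end of $x'$. The entries involving only the ends
  of $x'$ are those of the surface without $x$. So the integrand
  vanishes unless $x$ has as many rows as columns.

  By \eqref{e-two} and Lemma \ref{l-fibre}, the integral over the whole
  fibre is then a linear combination, with constant coefficients, of the
  integrands \eqref{e-one} at $x'$. Its integral over $\Gamma^T_{g,1}$
  tends to zero by assumption.

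  It remains to estimate the part $y'>T$ of the fibre, which is excluded
  from $W^T$. We apply Proposition \ref{p-sew} to the neck of length
  $y'$ and integrate over the moduli of the sphere. The leading term is
  a density on $\Gamma_{g,1}$ that does not depend on $y'$. It is zero,
  because the integral over the fibre converges. The remainder is
  exponentially small by Lemma \ref{l-remainder}.
\end{proof}

\subsection{Proof of Theorem \ref{t-main}}\label{ss-end}
In genus zero $n\geq3$, so part (i) is empty and part (ii) follows from
Proposition \ref{p-power} (iii). Let $g\geq1$ and assume the theorem in
lower genus. By Proposition \ref{p-ward}, $M^T\to0$.

If $g\geq2$, Proposition \ref{p-soft} (i) shows first that $I^T\to0$,
and then that all ordinary one-point functions tend to zero.

If $g=1$, the last two integrands in \eqref{e-one} vanish identically.
Indeed, by Lemma \ref{l-minors} we may assume that both spin structures
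are even. In flat coordinates the only left odd modulus is the odd
position $\vartheta$ of the puncture, and $D$ acts on $\Gamma_{1,1}$ as
$\partial_\vartheta$. The system is invariant under the automorphism
$\vartheta\mapsto-\vartheta$ of the left curve. So $\beta_{\tilde1}$
does not depend on $\vartheta$, and $D\beta_{\tilde1}=0$. The same
argument applies with left and right exchanged.

In both cases Proposition \ref{p-power} (ii) now gives part (i) of the
theorem for $n\leq1$. By Proposition \ref{p-soft} (ii) the two-point
functions at zero momentum tend to zero, and Proposition \ref{p-power}
(ii) gives part (i) for $n=2$. Part (ii) follows from Proposition
\ref{p-power} (iii). This completes the induction.\hfill$\square$

\appendix
\section{Sewing of the Mumford form}
\subsection{The sewing isomorphism}
Let $X$ be a family of possibly disconnected supercurves, with two
punctures $1,2$ of the same type and coordinates at them. Let $X_t$ be
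the plumbed family. In the R case we put $t=q$ and absorb $\alpha$ into
the coordinate $z_1$.

Let $\mathcal F$ be one of the sheaves of Section \ref{ss-mumford}, or
a line bundle trivialized on the neck. Let $H$ be the Hilbert space of
its sections over the boundary circles of the two discs. Let $H_X$ and
$N_t$ be the subspaces of sections that extend over the complement of
the discs and over the neck, respectively. The cohomology of $X_t$ is
computed by the Fredholm operator $H_X\oplus N_t\to H$.

Plumbing matches each Laurent monomial at $1$ with a multiple of one at
$2$. In each pair we choose a \emph{free} monomial, in such a way that
the other appears with a nonnegative power of $t$. Then $N_t$ is the
graph of a trace class operator on the span $H^f$ of the free
monomials. Fredholm operators that differ by a trace class operator
have canonically isomorphic determinant lines \cite{Segal}, and the
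same holds for Berezinians. Moreover $H^f$ differs from the space of
regular sections by finitely many monomials. We thus obtain the
\emph{sewing isomorphism}
\[
  B(X_t,\mathcal F)\cong B(X,\mathcal F),
\]
which is holomorphic in $t$. Changing the free monomial in finitely
many pairs multiplies it by a constant times a power of $t$.

For superconformal vector fields, the free monomials are the vector
fields that fix the punctures $1$ and $2$, except that only one of the
two copies of each mode of weight zero is included. The other copies
correspond to $q\partial_q$ and, in the R case, to $\partial_\alpha$. So
sewing identifies the canonical bundle at $X_t$ with that at $X$,
multiplied by $dq/q$ or by $[dq/q\,|\,d\alpha]$.

\subsection{Compatibility with the Mumford form}
\begin{prop}\label{p-mumford}
  Under the sewing isomorphisms,
  \[
    \Psi(X_t)=\kappa\,t^{-1}\frac{dq}q\,\Psi(X)\quad\text{\rm(NS)},\qquad
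    \Psi(X_t)=\kappa\,\Bigl[\frac{dq}q\Bigm|d\alpha\Bigr]\,\Psi(X)
    \quad\text{\rm(R)},
  \]
  where $\kappa\neq0$ is locally constant.
\end{prop}
\begin{proof}
  The Mumford form is composed of Serre duality and the isomorphisms
  \eqref{e-voronov}. Under the residue pairing, the spaces $H_X$ and
  $N_t$ for $\omega$ are the annihilators of those for $\cO$. The two
  trace class perturbations are therefore transposes of each other, and
  Serre duality commutes with sewing.

  Next let $\cM,\cN$ be even line bundles on $X$, trivialized over the
  discs. They induce line bundles $\cM_t,\cN_t$ on $X_t$ that are
  trivial over the neck and extend to the nodal curve $X_0$. We claim
  that \eqref{e-voronov} for these bundles commutes with sewing. The
  discrepancy is a holomorphic function of $t$, on a disc that does not
  depend on the trivializations. So it suffices to prove the claim
  modulo $t^N$ for each $N$.

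  Modulo $t^N$, both $N_t$ and $H^f$ contain the space $H_M$ of sections
  that vanish to order $M$ at both punctures, for some $M$. The sewing
  isomorphism is then induced by the projection
  $N_t/H_M\cong H^f/H_M$ between spaces of finite rank. Locally on the
  base, choose a meromorphic section $s$ of $\cM$ that equals $1$ to
  order $2M$ at both punctures. Modulo $t^N$ it is also a section of
  $\cM_t$, with the same divisor, and we may shrink the discs to avoid
  this divisor. We use $s$ to compute \eqref{e-voronov} on both $X$ and
  $X_t$. Multiplication by $s$ is the identity on $N_t/H_M$ and on
  $H^f/H_M$, and the contributions of the divisor are the same. This
  proves the claim.

  Now fix $t\neq0$. On the neck $D_1=iD_2$ in the R case and
  $D_1=(iz_2/t)D_2$ in the NS case. So $\Pi\D$ on $X_t$ is of the form
  $\cM_t$. Here $\cM$ is $\Pi\D$, twisted by the divisor of the puncture
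  $2$ in the NS case, and its trivialization on the second disc is
  multiplied by a constant depending on $t$. The claim applies, since it
  holds for all trivializations. Undoing the twist and returning to the
  standard free monomials only inserts Berezinians of finitely many
  monomials. These are constants times powers of $t$, and do not depend
  on the moduli.

  The formulas therefore hold up to a power of $t$, whose exponent
  depends only on the type of the node. By \cite{FKP2}, Theorem B, on
  the moduli space of stable supercurves $\Psi$ has a pole of order
  exactly two along the NS boundary divisor $t=0$, and of order exactly
  one along the R boundary divisor $q=0$. The sewing isomorphism for
  $\omega$ extends to $t=0$, so this determines the exponents.
\end{proof}

\end{document}
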